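# Finiteness and generic uniqueness of Dehn surgery descriptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given two closed non-Haken 3-manifolds, we prove that only finitely many one-cusped hyperbolic manifolds have them as Dehn fillings at distance at least 3. We bound the volume and systole of these manifolds. Consequently a non-Haken manifold arises by $p/q$-surgery with $q\ge3$ on only finitely many knots in $S^3$, and an algorithm lists them. We also prove that, for every non-trivial knot $K$, the slopes $r$ for which $K(r)$ has a unique surgery description have density one.

## 1. Introduction

All 3-manifolds are connected and oriented, and homeomorphisms preserve orientation. A *surgery description* of $M$ is a pair $(K,p/q)$, with $K$ a knot in $S^3$, such that $K(p/q)\cong M$. We study when there are finitely many descriptions, and when there is only one.

### Previous results

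**Finiteness** fails for integer slopes, by Osoinach [Os] and Abe–Jong–Luecke–Osoinach [AJLO]. Teragaito [Te] found a non-Haken Seifert manifold that is integer surgery on infinitely many hyperbolic knots. For each slope $1/q$, arbitrarily many knots can share a surgery [Li], and for every rational slope two knots can [HPW].

Cooper and Lackenby [CL] proved that any closed manifold is $p/q$-surgery with $q>22$ on only finitely many hyperbolic knots. Later cusp-area estimates lower this threshold. But the method needs a slope longer than $2\pi$, so it says nothing about short slopes, and in particular nothing about non-hyperbolic fillings.

**Uniqueness** has mostly been studied with the slope fixed. A slope $r$ is *characterising* for $K$ if $J(r)\cong K(r)$ implies $J=K$. After work of Lackenby [La] and Sorya [So], McCoy [M1, M2] proved that all but finitely many slopes with $q\ge3$ are characterising.

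Kegel and Schmalian [KS] allowed the other slope to vary. They proved that every non-trivial knot has infinitely many surgeries with a unique description, and that a hyperbolic L-space knot has infinitely many such integer surgeries. The slopes they find have density zero. They also asked whether one can decide if a given slope is characterising.

### New results

A closed 3-manifold is *non-Haken* if it is irreducible and contains no two-sided incompressible surface of positive genus. Examples are $S^3$, the small Seifert manifolds with finite homology, and all but finitely many surgeries on any small knot.

For a finitely generated group $\Gamma$, let
$$R(\Gamma)=\mathbb C[t_g:g\in\Gamma]/(t_1-2,\ t_gt_h-t_{gh}-t_{gh^{-1}}).$$
This algebra is finitely generated, and its maximal ideals are the $SL_2(\mathbb C)$-characters of $\Gamma$ [PS]. Let $N(M)\ge2$ be the maximum of $\dim R(\Pi)$ over the finitely many central extensions $\Pi$ of $\pi_1M$ by $\mathbb Z/2$. It is finite when $M$ is non-Haken (Lemma 3.1).

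Write $\operatorname{vol}(M)=v_3\|M\|$, where $\|M\|$ is the simplicial volume. For non-Haken $M$ this is the hyperbolic volume if $M$ is hyperbolic, and zero otherwise.

**Theorem A.** *There is a universal constant $C$ with the following property. Let $M_1,M_2$ be non-Haken, and put $N=\max_i N(M_i)$. Let $X$ be a one-cusped hyperbolic 3-manifold of finite volume, with slopes $\mu,\alpha$ at distance $\Delta\ge3$ such that $X(\mu)\cong M_1$ and $X(\alpha)\cong M_2$. Then*
$$\operatorname{vol}(X)\le\max_i\operatorname{vol}(M_i)+\frac{C\log N}{\Delta},\qquad \operatorname{sys}(X)\ge\frac1{CN^2},\qquad \Delta\le72N^2 .$$
*In particular, there are only finitely many such triples $(X,\mu,\alpha)$.*

There is no assumption on the lengths of the slopes, and both fillings may be non-hyperbolic.

**Corollary B.** *A non-Haken manifold has only finitely many surgery descriptions $(J,p/q)$ with $J$ non-trivial and $q\ge3$, and there is an algorithm that lists them. Hence it is decidable whether $p/q$ is characterising for $K$, whenever $q\ge3$ and $K(p/q)$ is non-Haken.*

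The second theorem concerns all knots and all competing descriptions.

**Theorem C.** *Let $K$ be a non-trivial knot.*

1. *Among the slopes $p/q$ with $|p|,|q|\le H$, the proportion for which $K(p/q)$ has a unique surgery description tends to $1$ as $H\to\infty$.*
2. *Let $K$ be hyperbolic and let $q\ge1$ be squarefree. For all but finitely many $p$, the manifold $K(p/q)$ has a unique surgery description if and only if $p/q$ is characterising.*

Part 1 strengthens the main theorem of [KS] from infinitely many slopes to almost all slopes. Combined with [M1], part 2 gives uniqueness for all but finitely many $p$ when $q\ge3$. It also gives uniqueness for every sufficiently large integer surgery on a hyperbolic L-space knot.

Teragaito's example shows that Theorem A is false for $\Delta=1$. We do not settle the case $\Delta=2$, or the case of Haken fillings.

### Method

Theorem A builds on the Culler–Shalen norm [CGLS, BZ] and on the volume function of a curve of characters [CCGLS, Du, GM]. The proof of the cyclic surgery theorem compares zeros of trace functions over a whole curve. We make this comparison on each superlevel set of the volume. The result is a differential inequality (Section 2), which forces the degree of the curve to be exponential in the loss of volume.

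Theorem C is proved independently, in Section 5. It uses correction terms and a cosecant series familiar from bounded remainder problems [Pe].

## 2. An inequality for the volume function

Let $\Sigma$ be a compact connected Riemann surface and let $\Lambda\cong\mathbb Z^2$. Let $\beta\mapsto e_\beta$ be a homomorphism from $\Lambda$ to the multiplicative group of meromorphic functions on $\Sigma$, with $e_\beta$ non-constant for $\beta\ne0$. Let $I$ be the finite set of zeros and poles of these functions. Put
$$h_\beta=\log|e_\beta|,\qquad d\theta_\beta=d\arg e_\beta,\qquad k_\beta(x)=-\operatorname{ord}_xe_\beta ,$$
and extend all three linearly to $\beta\in\Lambda\otimes\mathbb R$. The harmonic function $h_\beta$ is non-constant for every real $\beta\neq0$, since $k_\beta$ does not vanish identically.

For non-zero $\beta\in\Lambda$, let $z_\beta(x)$ be the order of vanishing of $e_\beta-1$ at $x$. It is zero if $e_\beta(x)\ne1$.

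**Proposition 2.1.** *Let $\mu,\alpha\in\Lambda$ be independent, and let $\delta=a\mu+b\alpha$ be a non-zero element of $\Lambda$ with $|a|+|b|\le2/3$. Suppose that $V:\Sigma\setminus I\to\mathbb R$ satisfies*
$$dV=\pm(h_\mu\,d\theta_\alpha-h_\alpha\,d\theta_\mu).$$
*Then $V$ extends continuously to $\Sigma$. Suppose also that $z_\mu\le z_\delta$ and $z_\alpha\le z_\delta$ on $\{V>V_0\}$. Then every point $x_0$ with $e_\mu(x_0)=1$ satisfies*
$$V(x_0)\le V_0+C\log d,\qquad d=\deg e_\mu+\deg e_\alpha,$$
*where $C$ is universal.*

*Proof.* Make $\mu,\alpha$ an orthonormal basis of $\Lambda\otimes\mathbb R$, ordered so that $dV=h_1d\theta_2-h_2d\theta_1$. Write
$$h=(h_1,h_2)=R(\cos\psi,\sin\psi),\qquad \omega=h_1dh_2-h_2dh_1=R^2d\psi .$$
The Cauchy–Riemann equations give $*dh_\beta=d\theta_\beta$, and hence $*dV=-\omega$.

**Step 1: behaviour at $I$.** In a coordinate $z$ centred at a point of $I$, we have $h=-k\log|z|+g$, with $k\in\mathbb R^2$ and $g$ harmonic. Write $u\times v=u_1v_2-u_2v_1$. Then
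$$dV=-(g\times k)\,d\arg z+h\times{*dg}.$$
The last term is $O(|\log|z||)\,|dz|$. Since $dV$ has zero period around small circles, $g(0)\times k=0$. Therefore
$$|dV|=|\omega|=O(|\log|z||)\,|dz|. \tag{1}$$
This is integrable along rays, so $V$ extends continuously.

**Step 2: level curves.** Let $\Omega_t=\{V>t\}$ and $L_t=\{V=t\}$. For almost every $t$, the set $L_t$ is a smooth closed 1-manifold on which $dV\ne0$, and it avoids $I$ and the zeros of $e_\mu-1$, $e_\alpha-1$ and $e_\delta-1$. Orient it as $\partial\Omega_t$.

Since $\omega=-*dV$, we have $R>0$ and $d\psi>0$ along $L_t$. Put
$$w(t)=\frac1{2\pi}\int_{L_t}d\psi,\qquad W(t)=\int_t^\infty w(s)\,ds .$$
Each $h_\beta$ with $\beta\neq 0$ has exactly $2w(t)$ zeros on $L_t$, all simple.

Let $\Gamma_\beta=\{h_\beta=0\}$, and define
$$m_\beta(t)=\frac1{2\pi}\int_{\Gamma_\beta\cap\Omega_t}|d\theta_\beta|,\qquad U_\beta(t)=\int_t^\infty m_\beta(s)\,ds=\frac1{2\pi}\int_{\Gamma_\beta}(V-t)_+\,|d\theta_\beta| .$$
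By Stokes' theorem, the total mass of $|d\theta_\beta|/2\pi$ on $\Gamma_\beta$ is $\sum_xk_\beta(x)_+$. So $m_\beta\le d$ for unit vectors $\beta$.

**Step 3: $U_\beta(t)$ is a seminorm in $\beta$.** We have
$$dV\wedge d\theta_\beta=dh_\beta\wedge{*dV}=-h_\beta\,dh_1\wedge dh_2,\qquad d(h_\beta\,\omega)=3h_\beta\,dh_1\wedge dh_2 .$$
Hence the form $(V-t)\,d\theta_\beta+\frac13h_\beta\,\omega$ is closed.

Integrate it over the boundary of $\Omega_t\cap\{h_\beta>0\}$, with small discs about $I$ removed. Along $\Gamma_\beta$ the boundary orientation makes $d\theta_\beta$ negative. By (1), the term $h_\beta\,\omega$ contributes nothing on the small circles in the limit. We obtain
$$U_\beta(t)=\frac1{6\pi}\int_{L_t}(h_\beta)_+\,\omega+\sum_{x\in I}(V(x)-t)_+\,k_\beta(x)_+ . \tag{2}$$
The right side is sublinear in $\beta$, and $U_{-\beta}=U_\beta$ by definition. This proves the claim.

**Step 4: counting zeros.** For $\beta\in\{\mu,\alpha,\delta\}$, put $n_\beta(t)=\sum_{x\in\Omega_t}z_\beta(x)$.

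Consider the number of solutions of $e_\beta=\zeta$ in $\Omega_t$, as $\zeta$ runs around the unit circle. Its mean is $m_\beta(t)$, and its value at $\zeta=1$ is $n_\beta(t)$. Its total variation is at most $2w(t)$, because $e_\beta(L_t)$ crosses the circle $2w(t)$ times. Thus
$$|n_\beta(t)-m_\beta(t)|\le w(t). \tag{3}$$

For $t\ge V_0$, the hypothesis gives $n_\mu,n_\alpha\le n_\delta$. Integrating (3) and using Step 3,
$$\max(U_\mu,U_\alpha)\le U_\delta+2W\le\tfrac23\max(U_\mu,U_\alpha)+2W .$$
Hence
$$U_\mu(t),\,U_\alpha(t)\le6W(t)\qquad(t\ge V_0). \tag{4}$$

**Step 5: a bound for $W$.** Let $m$ and $U$ be the averages of $m_\beta$ and $U_\beta$ over unit vectors $\beta$, and put $Y(t)=\int_t^\infty U(s)\,ds$. Then $Y'=-U$, and $U'=-m$ almost everywhere.

The average of $(h_\beta)_+$ is $R/\pi$, so (2) gives
$$Y(t)\ge\frac1{6\pi^2}\int_t^\infty\!\!\int_{L_s}R^3\,d\psi\,ds .$$
Along $\Gamma_\beta$, for unit $\beta$, we have $|dV|=R\,|d\theta_\beta|$. Each point of $L_s$ lies on $\Gamma_\beta$ for exactly two unit vectors $\beta$. Averaging therefore gives
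$$m(t)\ge\frac1{2\pi^2}\int_t^\infty\!\!\int_{L_s}R^{-1}\,d\psi\,ds .$$
Hölder's inequality, applied to $1=(R^3)^{1/4}(R^{-1})^{3/4}$, now yields
$$W^4\le C_1\,Y\,m^3 \tag{5}$$
with $C_1$ universal.

**Step 6: exponential growth.** Let $t\ge V_0$. By (4) and Step 3, $U\le9W$. So (5) gives $c^2U^4\le Ym^3$ for a universal $c>0$. Where $U>0$, this says that
$$-(U^{2/3})'\ge-c^{2/3}(Y^{2/3})' .$$
Both $U$ and $Y$ vanish for large $t$, so integration gives $U\ge cY$. It follows that $m\ge c^2Y$. Consequently
$$Y(t)\,e^{c(t-V_0)}\le Y(V_0)\le d/c^2\qquad(t\ge V_0). \tag{6}$$

Since $d\ge2$, we may assume $V(x_0)>V_0+2$. Put $t_1=V(x_0)-1$. We have $n_\mu(t)\ge1$ for $t<V(x_0)$, so (3) and (4) give
$$1\le U_\mu(t_1)+W(t_1)\le7W(t_1).$$
By (5), one of $Y(t_1)$ and $m(t_1)$ is at least a universal constant $c_0>0$. Both functions are non-increasing and $Y''=m$, so $Y(t_1-1)\ge c_0/2$. Taking $t=t_1-1$ in (6) proves the proposition. ∎

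## 3. Curves of characters

Let $X,\mu,\alpha,N$ be as in Theorem A. Put $G=\pi_1X$, and let $\Lambda$ be its peripheral subgroup.

Complete $\mu$ to a basis $\mu,\lambda$ of $\Lambda$ with $\alpha=p\mu+\Delta\lambda$. Choose an integer $n$ nearest to $p/\Delta$, and put $r=n\Delta-p$. Since $r$ is coprime to $\Delta\ge3$, we have $|r|\le(\Delta-1)/2$. The class
$$\delta=n\mu+\lambda=\frac{r\mu+\alpha}{\Delta}\qquad\text{therefore satisfies}\qquad\frac{|r|+1}{\Delta}\le\frac23 . \tag{7}$$

**Lemma 3.1.** *If $M$ is non-Haken, then $N(M)$ is finite.*

*Proof.* Otherwise some central extension $\Pi$ has a curve of characters. It then acts on a tree without inversions or a global fixed point [CS]. The central $\mathbb Z/2$ fixes a non-empty invariant subtree, on which $\pi_1M$ acts without a global fixed point. So $M$ contains an essential surface, a contradiction. ∎

**Lemma 3.2.** *Neither $\mu$ nor $\alpha$ is a boundary slope.*

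*Proof.* Since $H_1(M_1)$ is finite, $b_1(X)=1$. By [CGLS, Theorem 2.0.3], a boundary slope $\beta$ satisfies one of the following:

- $X(\beta)$ is Haken;
- $X(\beta)$ is a connected sum of two lens spaces;
- $X$ fibres with planar fibre of slope $\beta$;
- $X$ contains a closed incompressible surface that remains incompressible in every filling at distance greater than 1 from $\beta$.

Each is impossible for $\beta=\mu$ or $\alpha$, since both fillings are non-Haken. ∎

Put $f_\beta=\operatorname{tr}^2\beta-4$. Call an irreducible curve in the $SL_2(\mathbb C)$-character variety of $G$ *admissible* if it contains an irreducible character and no $f_\beta$ with $0\ne\beta\in\Lambda$ vanishes identically on it.

Let $\mathcal C$ be a finite union of distinct admissible curves, with reduced coordinate ring $\mathcal O$. Let $\Sigma$ be the smooth projective model, possibly disconnected, of the double cover of $\mathcal C$ given by choosing an eigenvalue of $\mu$. Points of $\Sigma$ lying over $\mathcal C$ are *finite*, and the others are *ideal*.

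At a generic point the chosen eigenline is preserved by $\Lambda$. Let $e_\beta$ be the square of the eigenvalue of $\beta$ on that line. It is meromorphic on $\Sigma$, and
$$f_\beta=(e_\beta-1)^2/e_\beta .$$
Define $z_\beta$ and $k_\beta$ as in Section 2. The total degree
$$d_\beta=\deg e_\beta=\sum_xz_\beta(x)=\sum_xk_\beta(x)_+$$
extends to a seminorm in $\beta$.

**Proposition 3.3.** *Let $\beta\in\{\mu,\alpha\}$.*

1. *If $z_\beta(x)>z_\delta(x)$, then $x$ is finite. Its character is either reducible or the character of a representation sending $\beta$ to $\pm1$.*
2. *$d_\beta\le6N$.*

*Proof.* Suppose that, at an ideal point, $f_\beta$ vanishes to higher order than $f_\delta$. Since $\beta$ is not a boundary slope, $X$ then contains a closed surface that is essential in $X(\beta)$. This is [CGLS, Proposition 1.6.1]; for arbitrary curves see [BZ, §4]. No such surface exists, so
$$z_\beta\le z_\delta\quad\text{at every ideal point.} \tag{8}$$

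For non-zero $\gamma\in\Lambda$ and $g\in G$, define
$$\tau_\gamma(g)=\operatorname{tr}(g\gamma)-\tfrac12\operatorname{tr}(g)\operatorname{tr}(\gamma)\in\mathcal O .$$
At a representation $\rho$ this equals $\operatorname{tr}(\rho(g)\rho(\gamma)_0)$, where $\rho(\gamma)_0$ is the traceless part of $\rho(\gamma)$. Let $\mathcal I_\gamma$ be the ideal generated by all the $\tau_\gamma(g)$. It contains $\tau_\gamma(\gamma)=f_\gamma/2$, so it has finite codimension.

Commuting non-zero traceless $2\times2$ matrices are proportional. Hence there is an invertible rational function $u$ on $\mathcal C$ with
$$\tau_\beta(g)=u\,\tau_\delta(g)\ \text{ for all }g,\qquad u^2=f_\beta/f_\delta .$$
At a finite point $x\in\Sigma$ we have $\operatorname{ord}_xu=z_\beta(x)-z_\delta(x)$.

If this order is positive, all the $\tau_\beta(g)$ vanish at $x$. The image of an irreducible representation spans the matrix algebra, so in that case $\rho(\beta)_0=0$. Together with (8), this proves part 1.

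For part 2, note that $\mathcal I_\beta=u\,\mathcal I_\delta$. For any fractional ideal $\mathcal I$, the relative index $[\mathcal I:u\mathcal I]$ is the sum of the orders of $u$ on the normalisation of $\mathcal C$. Indeed, the index is independent of $\mathcal I$, and the formula is clear when $\mathcal I$ is the integral closure of $\mathcal O$. Passing to the double cover and using (8),
$$d_\beta-d_\delta\le\sum_{x\text{ finite}}\operatorname{ord}_xu=2\left(\dim\mathcal O/\mathcal I_\beta-\dim\mathcal O/\mathcal I_\delta\right)\le2\dim\mathcal O/\mathcal I_\beta .$$

In $\mathcal O/\mathcal I_\beta$, the element $\epsilon=\frac12\operatorname{tr}\beta$ satisfies $\epsilon^2=1$ and $\operatorname{tr}(g\beta^{\pm1})=\epsilon\operatorname{tr}g$ for all $g$. By cyclic invariance, the trace function therefore factors through
$$G/\langle\!\langle\beta^2,[\beta,G]\rangle\!\rangle .$$
This group is a central extension of $\pi_1X(\beta)$ by a group of order at most 2. Traces generate $\mathcal O$, so $\mathcal O/\mathcal I_\beta$ is a quotient of one of the rings $R(\Pi)$. Its dimension is at most $N$.

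By (7), we conclude that
$$\max(d_\mu,d_\alpha)\le d_\delta+2N\le\tfrac23\max(d_\mu,d_\alpha)+2N .$$
This proves part 2. ∎

## 4. Proofs of Theorem A and Corollary B

### The distance

Take $\mathcal C$ to be the component containing a lift of the complete hyperbolic holonomy. It is a curve on which every $f_\beta$ with $\beta\ne0$ is non-constant [CGLS, Proposition 1.1.1]. So $d_\beta\ge1$ for all non-zero $\beta\in\Lambda$.

The open parallelogram with vertices $\pm\mu/d_\mu$ and $\pm\alpha/d_\alpha$ thus contains no non-zero lattice point. By Minkowski's theorem its area $2\Delta/(d_\mu d_\alpha)$ is at most 4. Proposition 3.3 gives $\Delta\le72N^2$.

### The volume

We use the following properties of the volume of a representation $\rho:G\to SL_2(\mathbb C)$. See [CCGLS, §4.5], [Du, §2], [Fr] and [BBI].

- It is a continuous function of the character. It vanishes on reducible characters and equals $\pm\operatorname{vol}(X)$ at the complete structure.
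- If $\rho(\beta)=\pm1$ for a slope $\beta$, it equals the volume of the induced projective representation of $\pi_1X(\beta)$. Its absolute value is then at most $v_3\|X(\beta)\|$.
- Away from finitely many points of $\Sigma$ it satisfies Hodgson's formula
$$d\operatorname{Vol}=\pm\tfrac12(h_\mu d\theta_\lambda-h_\lambda d\theta_\mu)=\pm\frac1{2\Delta}(h_\mu d\theta_\alpha-h_\alpha d\theta_\mu).$$

Keep the same curve $\mathcal C$. Let $x_0\in\Sigma$ lie over the complete structure, so that $e_\mu(x_0)=1$, and restrict to the component of $\Sigma$ containing $x_0$.

Put $V=\pm2\Delta\operatorname{Vol}$, with the sign chosen so that $V(x_0)=2\Delta\operatorname{vol}(X)$. As a primitive of a form that is smooth off $I$, the function $V$ extends over all points outside $I$. Put $V_0=2\Delta\max_i\operatorname{vol}(M_i)$.

By Proposition 3.3(1), we have $|V|\le V_0$ wherever $z_\mu>z_\delta$ or $z_\alpha>z_\delta$. So Proposition 2.1 applies, with $d\le12N$. It gives
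$$2\Delta\operatorname{vol}(X)\le2\Delta\max_i\operatorname{vol}(M_i)+C\log(12N).$$
Since $N\ge2$, this is the required bound after enlarging $C$.

### The systole

We show that a short geodesic produces many characters, by opening its cone angle to multiples of $2\pi$. The normalised length $\hat L$ of a real homology class on a cusp torus is its length when the torus is scaled to area 1. We need two results.

**Drilling** ([BB], [FPS, Corollary 6.13]). There is a universal $\varepsilon_0>0$ with the following property. If $c$ is a shortest geodesic of $X$ and has length $\ell<\varepsilon_0$, then $X\setminus c$ is hyperbolic, and the meridian $\sigma$ of $c$ has normalised length $L\ge\ell^{-1/2}$.

**Generalised filling** (Hodgson–Kerckhoff [HK, §1]). Any real Dehn surgery coefficients $(c_1,c_2)$ with
$$\hat L(c_1)^{-2}+\hat L(c_2)^{-2}<7.5832^{-2}$$
are realised by a hyperbolic structure, obtained by radial deformation of the complete one. The coefficients are local coordinates on the deformation space along the way, so these structures vary smoothly with $(c_1,c_2)$. There is no restriction on cone angles.

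We may assume $\ell=\operatorname{sys}(X)<\varepsilon_0$ and $L\geq 11$, since otherwise $\ell$ has a universal lower bound. Choose $s>0$ with $\hat L(s\mu)=11$ in $X\setminus c$. For $1\le v\le L/11$, the coefficients $(s\mu,\sigma/v)$ give a hyperbolic cone manifold with cone angles $2\pi/s$ and $2\pi v$.

By the Schläfli formula, its volume strictly decreases with $v$. This positive volume is the volume of its holonomy $\rho_v$. Hence the $\rho_v$ are irreducible and have distinct characters.

The $\rho_v$ are deformations of the complete holonomy of $X\setminus c$, so they lift continuously to $SL_2(\mathbb C)$. For integers $j$, the matrix $\rho_j(\sigma)$ alternates between $1$ and $-1$. We thus obtain at least $L/22-1$ distinct irreducible characters $\chi_j$ of $G$. The function $f_\mu$ takes the same value at all of them.

Varying $s$ with $j$ fixed deforms $\chi_j$ through characters of $G$ and changes $f_\mu$. So $\chi_j$ lies on an irreducible curve on which $f_\mu$ is non-constant. If $\beta\in\Lambda$ is not a multiple of $\mu$, then $\rho_j(\beta)$ has non-zero translation length, so $f_\beta(\chi_j)\ne0$. This curve is therefore admissible.

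Apply Proposition 3.3 to the union of these curves. On the union, $f_\mu$ has total degree $d_\mu$. Hence
$$L/22-1\le d_\mu\le6N,$$
and $\ell\ge L^{-2}\ge1/(CN^2)$.

By Jørgensen–Thurston, there are finitely many hyperbolic manifolds with volume bounded above and systole bounded below. Each has finitely many slopes of norm at most $6N$. This proves Theorem A. ∎

### Proof of Corollary B

Let $J(p/q)\cong M$, with $M$ non-Haken, $J$ non-trivial and $q\ge3$. Then $|p|=|H_1(M)|$.

*Hyperbolic knots.* Theorem A with $M_1=S^3$ gives finitely many pairs.

*Torus knots.* If $J=T_{a,b}$, then either $|p-qab|=1$, or $|p-qab|$ is the order of one of the three singular fibres of $M$. This bounds $q|ab|$.

*Satellite knots.* Choose a non-trivial companion $J_0$ of $J$ that is not itself a satellite. The companion torus compresses in both $S^3$ and $M$, and these fillings have distance greater than 1. By [CGLS, Theorem 2.0.1], $J$ is an $(r,s)$-cable of $J_0$, with $s\ge2$. By [Go, §7],
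$$|p-qrs|=1\qquad\text{and}\qquad M\cong J_0(p/(qs^2)).$$
There are finitely many such descriptions of $M$ by the first two cases. Each leaves finitely many choices of $(q,r,s)$.

*The algorithm.* From a triangulation of $M$, compute presentations of the groups $\Pi$ and the rings $R(\Pi)$. Then compute $N(M)$ using Gröbner bases. The number of tetrahedra bounds $\|M\|$. So Theorem A gives computable bounds for $q$ and for the volume and systole of a hyperbolic $J$.

The exterior of such a knot has a triangulation with at most $C\operatorname{vol}/\min(1,\operatorname{sys})^3$ tetrahedra [DJLT]. List all triangulations of at most this size. Decide which are knot exteriors, and find their meridians [JS]. Test the finitely many slopes using the solution of the homeomorphism problem [Ku].

The torus knots and cables are then found from the bounds above, since Seifert invariants are computable. Surgeries on the unknot are recognised by the classification of lens spaces. Finally, knot equivalence is decidable, so the list determines whether $p/q$ is characterising. ∎

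## 5. Proof of Theorem C

By mirroring $K$, it suffices to treat $p,q>0$. Any description of $M=K(p/q)$ has the form $(J,p/q')$, where $q'$ may be negative. Let $\mu,\mu'\in H_1(M)$ be the two meridians, and let $\gamma,\gamma'$ be the cores of the two surgery solid tori.

Each meridian generates $H_1(M)=\mathbb Z/p$. Their self-linking numbers are $-q/p$ and $-q'/p$, and $\mu'=\pm q'[\gamma']$. Writing $\mu'=k\mu$, we obtain the congruence used in [KS]:
$$k^2q\equiv q'\pmod p. \tag{9}$$

There are at least a constant times $H^2$ slopes with $p,q\le H$. So a set of slopes has density zero if, for each $p$, its denominators lie in $o(p)$ residue classes modulo $p$.

### Bounded $q'$

We recall the surgery formula for correction terms [NW, Proposition 1.6]. The spin$^c$ structures on $K(p/q)$ are labelled by $\mathbb Z/p$ so that adding the suitably oriented meridian adds $q$. For $0\le i<p$,
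$$d(K(p/q),i)=D_{p,q}(i)-2\max\{V_{\lfloor i/q\rfloor}(K),V_{\lceil(p-i)/q\rceil}(K)\}. \tag{10}$$
Here $D_{p,q}$ is the corresponding function for the unknot. The $V_j(K)$ are non-negative integers with $V_j-V_{j+1}\in\{0,1\}$.

For $q<p$ and $0\le i<p+q$, we have [OS]
$$D_{p,q}(i)=\frac{(2i+1-p-q)^2}{4pq}-\frac14-D_{q,\,p\bmod q}(i\bmod q). \tag{11}$$
Consequently
$$D_{p,q}(i+q)-D_{p,q}(i)=\frac{2i+1-p}{p}\qquad(0\le i<p). \tag{12}$$
The lens space and its meridian depend only on $q$ modulo $p$. So (12) also holds for $q>p$, after translating the labels.

**Lemma 5.1.** *Suppose $K(p/q)\cong J(p/q')$ with $0<|q'|<p$, and put $B=3+2V_0(K)$. Then there is an integer $y$ with $y^2\equiv qq'\pmod p$ and*
$$\sum_{h=1}^{p-1}\frac{\sin^2(\pi hy/p)}{h^2\sin^2(\pi hq/p)}\le\pi^2B^2 . \tag{13}$$

*Proof.* Apply (10) and (12) to $J$, or to its mirror if $q'<0$. Adding $\mu'$ changes the first term of (10) by at most 1, and changes the maximum by at most 1. So it changes the correction term by at most 3.

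In the labels coming from $K$, adding $\mu'$ adds $y=kq$. By (9), $y^2\equiv qq'$. Writing $D=D_{p,q}$, formula (10) gives
$$|D(i+y)-D(i)|\le B\qquad\text{for all }i.$$

Take normalised Fourier coefficients on $\mathbb Z/p$. From (12), for $0<h<p$,
$$2|\sin(\pi hq/p)|\,|\hat D(h)|=\frac1{p\,|\sin(\pi h/p)|}\ge\frac1{\pi h}.$$
Parseval's identity for $D(i+y)-D(i)$ now gives (13). ∎

**Lemma 5.2.** *Fix $q'\ne0$. The slopes $p/q$ for which $K(p/q)\cong J(p/q')$ for some $J$ have density zero.*

*Proof.* Define closed subsets of $(\mathbb R/\mathbb Z)^2$ by
$$Z_n=\Big\{(u,\theta):\sum_{h=1}^n\frac{\sin^2\pi hu}{1+h^2\sin^2\pi h\theta}\le\pi^2B^2\Big\}.$$
They decrease with $n$. We claim that their intersection has measure zero.

Fix an irrational $\theta$, and let $E$ be the corresponding slice of the intersection. There are infinitely many $h$ with $h|\sin\pi h\theta|\le\pi$. Along these, $\sin\pi hu\to0$ for every $u\in E$, so $\int_E\sin^2\pi hu\,du\to0$. By the Riemann–Lebesgue lemma the same integrals tend to $|E|/2$. Hence $|E|=0$, and Fubini's theorem gives $|Z_n|\to0$.

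Let $a$ be the inverse of $q'$ modulo $p$. The points
$$(y/p,\ ay^2/p),\qquad y\in\mathbb Z/p,$$
become equidistributed as $p\to\infty$. Indeed, their Weyl sum at frequency $(b_1,b_2)$ is a quadratic Gauss sum. It has modulus at most $\sqrt{2|b_2|p}$ if $b_2\ne0$. It vanishes for large $p$ if $b_2=0$ and $b_1\neq0$. So at most $(|Z_n|+o(1))\,p$ of these points lie in $Z_n$.

By Lemma 5.1, for large $p$ each exceptional $q$ is congruent to $ay^2$ for one of the points in $Z_n$. Since $n$ is arbitrary, there are $o(p)$ exceptional residue classes. ∎

### Large $q'$

Here we follow the geometric approach of [La, So, KS]. We use the following facts, from [So, Propositions 3.5 and 3.6] and [KS, §4]. Let $J$ be non-trivial and $|q'|>8$.

If $J$ is an $(r,s)$-cable of a possibly trivial knot $J_0$, with $|p-q'rs|=1$, then $J(p/q')\cong J_0(p/(q's^2))$. Otherwise the JSJ decomposition of $J(p/q')$ is obtained by filling the outermost JSJ piece of the exterior of $J$. The core $\gamma'$ is then one of the following:

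- (a) a geodesic in a hyperbolic piece, whose length tends to zero as $|q'|\to\infty$, uniformly in $J$ and $p$;
- (b) a singular fibre of order $|q'|$;
- (c) a singular fibre of order $|p-q'rs|$, when $J$ is an $(r,s)$-cable or torus knot.

Let $B_0\ge7$ exceed the orders of all singular fibres in the exterior of $K$. Discard the slopes with $q$ below a sufficiently large constant. If $K$ is an $(r,s)$-cable or torus knot, also discard those with $|p-qrs|\le B_0$. Both sets have density zero.

By the facts above and Thurston's Dehn filling theorem, there is $\varepsilon=\varepsilon(K)>0$ with the following property. For every remaining slope, $\gamma$ is the only curve in $M$ that is either a primitive geodesic shorter than $\varepsilon$ or a singular fibre of order greater than $B_0$. Moreover, $M$ is not a lens space, and its Seifert pieces have unique fibrations.

Choose $Q>\max(8,B_0)$ so that the geodesic in (a) is shorter than $\varepsilon$ whenever $|q'|>Q$.

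Suppose $M\cong J(p/q')$ with $|q'|>Q$. As long as $J$ is a cable with $|p-q'rs|=1$, replace the description by that of its companion. This only increases $|q'|$. Afterwards there are two cases.

*Case 1: $\gamma'$ is isotopic to $\gamma$.* By the Gordon–Luecke theorem [GL], the description is $(K,p/q)$. If the original description was different, then a replacement occurred. So for some $s\ge2$,
$$s^2\mid q\qquad\text{and}\qquad p\equiv\pm1\pmod{q/s}. \tag{14}$$
We have $q/s\ge\sqrt q$, and there are $q^{o(1)}$ choices of $s$. Hence at most $H^{3/2+o(1)}$ slopes with $p,q\le H$ satisfy (14).

*Case 2: $\gamma'$ is not isotopic to $\gamma$.* Then (c) holds, $|p-q'rs|\le B_0$, and $\gamma'$ is one of the finitely many singular fibres in the exterior of $K$. Thus $q'$ divides $p+j$ for some $|j|\le B_0$, which leaves $p^{o(1)}$ possibilities for $q'$.

Also $[\gamma']=w\mu$, with $w$ in a finite set depending only on $K$. By (9), $qq'w^2\equiv1\pmod p$. So $q$ lies in $p^{o(1)}$ residue classes.

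Both cases produce sets of density zero. Lemma 5.2 handles the finitely many values of $q'$ with $|q'|\le Q$. This proves part 1.

### Fixed squarefree $q$

Now let $K$ be hyperbolic, fix a squarefree $q$, and let $p$ be large. Then $M$ is hyperbolic, and $\gamma$ is its only primitive geodesic shorter than some $\varepsilon(K)$. If $|q'|>Q$, we are in Case 1. Since (14) is impossible, the description is $(K,p/q)$.

Suppose $|q'|\le Q$, and choose $y$ in Lemma 5.1 with $|y|\le p/2$. The term $h=1$ of (13) gives $|y|\le\pi^2Bq/2$. For large $p$, the congruence $y^2\equiv qq'$ is therefore an equality. So $q'>0$, and $q$ divides $q'$ because $q$ is squarefree.

By (10) and (11), the largest correction term of $K(p/q)$ is $p/(4q)+O(1)$. That of $J(p/q')$ is at most $p/(4q')+O(1)$, with error independent of $J$. Hence $q'\le q$ for large $p$.

So $q'=q$. Every description of $M$ has slope $p/q$, which proves part 2. ∎
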